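\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newcommand\rk{\operatorname{rk}}
\newcommand\SU{\operatorname{SU}}
\newcommand\cO{\mathcal{O}}
\newcommand\cB{\mathcal{B}}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cP{\mathcal{P}}
\newcommand\cW{\mathcal{W}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Base points of generalized theta functions of level one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every smooth complex projective curve $C$ of genus at least two, we determine the ranks $r$ for which the generalized theta linear system on $\SU_C(r)$ is base point free. This happens exactly when $r\leq 3$, or when $r=4$ and $C$ is not hyperelliptic. In particular every such curve carries a semistable bundle of rank five without a theta divisor.
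\end{abstract}

\maketitle

\section{Introduction}
Let $C$ be a smooth connected complex projective curve of genus $g\geq 2$, and let $r\geq 2$ be an integer. We write $\SU_C(r)$ for the moduli space of semistable vector bundles on $C$ of rank $r$ and trivial determinant. Its Picard group is generated by an ample line bundle $\cL$ (see \cite{DN}). The sections of $\cL$ are the generalized theta functions of level one. The surveys \cite{B1,B2,Po2} give an account of the subject.

For $r=2$ the linear system $|\cL|$ has no base points. This is a theorem of M. Raynaud \cite{R}, who proved the same for $r=3$ when $g=2$ or when $C$ is general. A. Beauville \cite{B3} settled the case $r=3$, $g=3$. Raynaud also discovered that base points do occur. His examples are obtained by Fourier transform from the Jacobian, and have rank $n^g$ for $n\geq 2$ dividing $g$. Since then it has been a basic problem to decide for which curves and which ranks $|\cL|$ is free. The problem is discussed in each of the surveys above.

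Further base points were found by M. Popa \cite{Po1} and O. Schneider \cite{S}, and D. Arcara \cite{A} showed that they exist for all $r\geq 2^g$. To our knowledge the smallest ranks so far are those of C. Pauly \cite{P1}, who constructed base points for $r\geq g+2$ on every curve, and for $r\geq 4$ on hyperelliptic curves. He also described the base locus for $r=4$, $g=2$ in \cite{P2}. For a non-hyperelliptic curve these results leave open the whole range $4\leq r\leq g+1$.

We solve the problem for all curves and all ranks (cf. Theorem \ref{main}). The answer does not involve the genus. Base points exist in rank five on every curve, and in rank four they exist only on hyperelliptic curves.

\subsection{Precise results}
We begin by translating the problem into a question about sections of vector bundles on $C$.

\subsubsection{The theta map}
Let $J^d$ be the variety of line bundles of degree $d$ on $C$, and let $\Theta\subset J^{g-1}$ be the Riemann theta divisor. By Beauville, Narasimhan and Ramanan \cite{BNR}, there is an isomorphism
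$$H^0(\SU_C(r),\cL)^*\simeq H^0(J^{g-1},\cO(r\Theta)),$$
which identifies the rational map given by $|\cL|$ with the {\em theta map}
$$\SU_C(r)\dashrightarrow |r\Theta|,\qquad V\longmapsto \{N\in J^{g-1}\ |\ H^0(V\otimes N)\neq 0\}.$$
Moreover $V$ is a base point of $|\cL|$ if and only if $H^0(V\otimes N)\neq 0$ for all $N\in J^{g-1}$.

\subsubsection{Base bundles}
We call a vector bundle $E$ on $C$ a {\em base bundle} if it is semistable, $\chi(E)=0$, and $H^0(E\otimes L)\neq 0$ for every line bundle $L$ of degree zero. A semistable bundle with $\chi=0$ can be written as $V\otimes N$ with $\det V$ trivial and $N\in J^{g-1}$. Hence $|\cL|$ has a base point on $\SU_C(r)$ if and only if $C$ carries a base bundle of rank $r$.

\subsubsection{The main result}
Curves of genus two are counted as hyperelliptic.

\begin{theorem}\label{main}
Let $C$ be a smooth connected complex projective curve of genus $g\geq 2$. The linear system $|\cL|$ on $\SU_C(r)$ is base point free if and only if one of the following holds:
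\begin{enumerate}
\item $r\leq 3$;
\item $r=4$ and $C$ is not hyperelliptic.
\end{enumerate}
\end{theorem}

\begin{remark}
The base bundles of rank five are explicit. Take five general points $p_\alpha$ of $C$, indexed by $\mathbb{Z}/5$, and a line bundle $N$ of degree $g-3$. The bundle is obtained by gluing the five line bundles $N(p_\alpha+p_{\alpha+1}+p_{\alpha+3})$ in a cycle at the points $p_\alpha$. See Example \ref{five}.
\end{remark}

\begin{remark}
The main content of Theorem \ref{main} is in ranks four and five. Rank three drops out of the argument for rank four. The existence of base points of rank four on hyperelliptic curves is due to Pauly \cite{P1}, and to Raynaud \cite{R} for $g=2$. We reprove it in Example \ref{four}, since this takes only a few lines.
\end{remark}

\subsection{Idea of proof}
Both halves of the proof rest on finding the divisor of a determinant on the Jacobian $J$.

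\subsubsection{Existence}
For a bundle glued from a cycle of line bundles of degree $g$, the determinant that computes the cohomology of its twists has only two terms. Each term is a product of translates of the Riemann theta function. We choose the line bundles so that the two products have the same factors, in a different order. For one value of the gluing parameter the determinant then vanishes identically. With five line bundles there is enough room to do this and keep the bundle semistable.

\subsubsection{Non-existence}
Let $E$ be a base bundle of rank at most four. We show that $E\otimes L$ has a unique section for general $L\in J$. These sections form a line bundle $\cB^{-1}$ on $J$. One determinant bounds $\cB$ from above and another bounds it from below. Together they force $E$ to have rank four and $\cB$ to be twice a principal polarization. Theta functions of order two are even, so the sections acquire a symmetry. Combining this symmetry with the residue theorem, we obtain a bundle of rank two and degree $2g$ with at least $g+2$ sections. By Clifford's theorem, $C$ is hyperelliptic.

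The study of base points through direct images on the Jacobian goes back to Raynaud \cite{R}, and was developed by G. Hein \cite{H}.

\section{Notation and some definitions}
We write $K$ for the canonical bundle of $C$ and put $E'=K\otimes E^*$ for a vector bundle $E$. Subbundles are always saturated. If $E$ is a base bundle, then so is $E'$ by Serre duality, and so is $E\oplus N$ for every $N\in J^{g-1}$.

Put $J=J^0$. Let $\theta$ be the class of the principal polarization and $\widehat{J}=\operatorname{Pic}^0(J)$. Numerical equivalence on $J$ is denoted by $\equiv$. For a line bundle $\cM$ on $J$, we have the homomorphism $\phi_{\cM}:J\rightarrow \widehat{J}$ sending $x$ to $t_x^*\cM\otimes \cM^{-1}$. For $A\in J^{d+1}$, we consider the curve
$$i_A:C\longrightarrow J^d,\qquad q\longmapsto A(-q).$$
When $d=0$, the pullback $i_A^*:\widehat{J}\rightarrow J$ is an isomorphism that does not depend on $A$. We denote it by $i^*$. Our references for standard facts on Jacobians and abelian varieties are \cite{ACGH,BL}.

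Fix a point $o\in C$. Let $\cP$ be the Poincar\'e bundle on $C\times J$ that is trivial on $\{o\}\times J$, and let $\cP_z$ be its restriction to $\{z\}\times J$. Let $\pi:C\times J\rightarrow J$ be the projection. We omit pullbacks from $C$ in the notation. For a vector bundle $E$ on $C$, the complex $R\pi_*(E\otimes \cP)$ is represented by a map of vector bundles
\begin{equation}\label{complex}
d:F_0\longrightarrow F_1 .
\end{equation}
The line bundle $\Delta(E)=\det F_1\otimes (\det F_0)^{-1}$ has class $\rk(E)\,\theta$. For $N\in J^{g-1}$, the determinant of any complex \eqref{complex} for $N$ cuts out the theta divisor
$$\Theta_N=\{L\in J\ |\ H^0(N\otimes L)\neq 0\}.$$
The sequence $0\rightarrow E(-z)\rightarrow E\rightarrow E_z\rightarrow 0$ gives $\Delta(E(-z))\simeq \Delta(E)\otimes \cP_z^{\rk E}$. In particular
\begin{equation}\label{poincare}
\cO(\Theta_N)\otimes \cP_z\simeq \cO(\Theta_{N(o-z)}).
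\end{equation}
Thus the line bundles $\cP_z$ generate $\widehat{J}$.

\section{Properties of the Jacobian}
This section contains four lemmas that do not involve vector bundles. The first three are standard.

\begin{lemma}\label{translates}
Let $d$ be an integer.
\begin{enumerate}
\item A rational map from $J^d$ that is constant on $i_A(C)$ for general $A\in J^{d+1}$ is constant.
\item If $Y\subset J^d$ is closed of codimension at least two, then $i_A(C)$ misses $Y$ for general $A\in J^{d+1}$.
\item If $Y\subset J^d$ is an irreducible divisor, then $Y+C=J^{d+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), the map takes the same value at $L$ and $L(p-q)$ for general $L,p,q$. Applying this $g$ times, we see that it takes the same value at two general points. Part (2) holds because $\dim (Y+C)<g$. If (3) fails, then $Y+C$ is an irreducible divisor and equals $Y+p$ for every $p\in C$. Then $Y$ is invariant under all translations by $p-q$, and these generate $J$. This is absurd.
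\end{proof}

\begin{lemma}\label{ample}
Let $\cM$ be a line bundle on $J$. Let $T$ be a subset of $\widehat{J}$ whose differences lie in no proper closed subgroup. If $H^0(\cM\otimes \tau)\neq 0$ for all $\tau\in T$, then $\cM$ is ample.
\end{lemma}
\begin{proof}
Let $X$ be the identity component of $\ker \phi_{\cM}$. For $\tau\in T$ the bundle $\cM\otimes\tau$ has a non-zero section, so it is trivial on $X$ (see \cite[\S 3.3]{BL}). The differences of elements of $T$ therefore lie in the kernel of the surjection $\widehat{J}\rightarrow \widehat{X}$. Hence $X=0$. A non-degenerate line bundle with a non-zero section is ample.
\end{proof}

\begin{lemma}\label{degree}
If $\cM$ is an ample line bundle on $J$, then $\cM\cdot \theta^{g-1}\geq g!$. Equality holds only if $\cM\equiv \theta$.
\end{lemma}
\begin{proof}
Let $\lambda_1,\dots,\lambda_g>0$ be the eigenvalues of the Hermitian form of $\cM$ with respect to that of $\theta$. Then $\cM\cdot\theta^{g-1}=(g-1)!\sum\lambda_i$ and $\prod \lambda_i=h^0(\cM)\geq 1$. The lemma follows from the inequality of arithmetic and geometric means.
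\end{proof}

\begin{lemma}\label{lines}
Let $\cM$ be an ample line bundle on $J$, and let $f:J\dashrightarrow \mathbb{P}^n$ be defined by a linear subsystem of $|\cM|$ without fixed components. If the image of $f$ is not contained in a line, then for general $A\in J^1$ the curve $f(i_A(C))$ is not contained in a line.
\end{lemma}
\begin{proof}
For general $A$, the curve $i_A(C)$ misses the base locus by Lemma \ref{translates}(2). Thus $f\circ i_A$ is a morphism that pulls back $\cO(1)$ to $i_A^*\cM$. In particular it is not constant. Suppose that its image is a line $\ell(A)$ for general $A$. By hypothesis the rational map $A\mapsto \ell(A)$ is not constant.

Fix a general $B\in J^2$ and put $\ell_q=\ell(B(-q))$. By Lemma \ref{translates}(1), the line $\ell_q$ varies with $q$. For general $q,q'$, the lines $\ell_q$ and $\ell_{q'}$ meet at the point
$$x(q,q')=f(B(-q-q')).$$
Lines that meet pairwise either pass through one point or lie in one plane. The first case is excluded, since $q\mapsto x(q,q')$ is the non-constant map $f\circ i_{B(-q')}$. So the lines lie in a plane $\Pi$, and $q\mapsto \ell_q$ defines a non-constant morphism $h$ from $C$ to the dual plane of $\Pi$. Its image is not a line, because the $\ell_q$ are not concurrent. Let $\nu:C\rightarrow \overline{C}$ be the induced map to the normalization of $h(C)$.

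For general $q'$, the point $h(q')$ is a smooth point of $h(C)$. The map $q\mapsto x(q,q')$ is the composition of $h$ with the projection from that point. Therefore
$$i_{B(-q')}^*\cM\simeq h^*\cO(1)\otimes \cO_C(-\nu^*\nu_*q').$$
Comparing this for two general points $q'$ and $q''$, we find that the endomorphisms $i^*\circ \phi_{\cM}$ and $\nu^*\nu_*$ of $J$ agree on $\cO_C(q''-q')$. Hence they are equal. The first is an isogeny, so $\overline{C}$ has genus at least $g$. Since $g\geq 2$, the map $\nu$ is an isomorphism. It follows that $\phi_{\cM}$ is an isomorphism, and so $h^0(\cM)=1$. Then $f$ is constant, which is a contradiction.
\end{proof}

\section{Cycles of line bundles}\label{cycles}
In this section we construct base bundles. Let $r\geq 4$, and let the index $\alpha$ run through $\mathbb{Z}/r$. Choose distinct points $p_\alpha\in C$ and line bundles $M_\alpha$ of degree $g$. Fix trivializations of the fibers of $M_\alpha$ at $p_\alpha$ and at $p_{\alpha+1}$.

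\begin{definition}
The cycle on $(M_\alpha,p_\alpha)$ with gluing constants $\lambda_\alpha\in\mathbb{C}^*$ is the subsheaf $E\subset \bigoplus_\alpha M_\alpha$ of local sections $(s_\alpha)$ such that
$$s_\alpha(p_\alpha)=\lambda_\alpha\, s_{\alpha-1}(p_\alpha)\quad\text{for all }\alpha .$$
\end{definition}

A cycle is a vector bundle of rank $r$ and degree $r(g-1)$, so $\chi(E)=0$.

\subsection{The determinant of a cycle}

\begin{proposition}\label{vanish}
Assume that
\begin{equation}\label{star}
M_\alpha(-p_{\alpha+1})\simeq M_{\alpha+2}(-p_{\alpha+2})\quad\text{for all }\alpha .
\end{equation}
Then the gluing constants can be chosen so that $H^0(E\otimes L)\neq 0$ for all $L\in J$.
\end{proposition}
\begin{proof}
Let $U\subset J$ be the open set where $h^0(M_\alpha\otimes L)=1$ for all $\alpha$. A line bundle of degree $g$ with two independent sections is residual to an effective divisor of degree $g-2$. Hence the complement of $U$ has codimension two. On $U$, the sheaves $\cH_\alpha=\pi_*(M_\alpha\otimes \cP)$ are line bundles, and we have the evaluation maps
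$$u_\alpha:\cH_\alpha\longrightarrow \cP_{p_\alpha},\qquad v_\alpha:\cH_\alpha\longrightarrow \cP_{p_{\alpha+1}}.$$
Over $U$, these are complexes \eqref{complex} for $M_\alpha(-p_\alpha)$ and $M_\alpha(-p_{\alpha+1})$ respectively. So their divisors are the restrictions of $\Theta_{M_\alpha(-p_\alpha)}$ and $\Theta_{M_\alpha(-p_{\alpha+1})}$. By \eqref{star}, the maps $v_\alpha$ and $u_{\alpha+2}$ have the same divisor.

The products $\prod u_\alpha$ and $\prod v_\alpha$ are sections of the same line bundle $\bigotimes_\alpha (\cH_\alpha^{-1}\otimes \cP_{p_\alpha})$, and they have the same divisor. Their ratio is an invertible function on $U$. It extends to $J$, so it is a constant $\kappa\neq 0$.

For $L\in U$, the space $H^0(E\otimes L)$ is the kernel at $L$ of the map
$$\bigoplus_\alpha \cH_\alpha\longrightarrow \bigoplus_\alpha \cP_{p_\alpha},\qquad (s_\alpha)\longmapsto (u_\alpha s_\alpha-\lambda_\alpha v_{\alpha-1}s_{\alpha-1}).$$
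The determinant of this map is $\prod u_\alpha-\prod\lambda_\alpha\prod v_\alpha$. It vanishes identically if $\prod \lambda_\alpha=\kappa$. This proves the claim on $U$, and semicontinuity gives it on $J$.
\end{proof}

\subsection{Semistability}

\begin{lemma}\label{small}
Let $E$ be a cycle on $(M_\alpha,p_\alpha)$ with any gluing constants.
\begin{enumerate}
\item If $M_0\not\simeq M_1$, then $E$ has no line subbundle with $\chi>0$.
\item If in addition $M_0\not\simeq M_2$ and $H^0(M_2\otimes M_1^{-1}(p_1))=0$, then $E$ has no subbundle of rank two with $\chi>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a non-zero subbundle $G\subset E$, let $\varphi_\alpha:G\rightarrow M_\alpha$ be the components of the inclusion. They are not all zero. On the fiber at $p_\alpha$ we have $\varphi_\alpha=\lambda_\alpha\varphi_{\alpha-1}$. So if each $\varphi_\alpha$ is either zero or surjective, then all of them are surjective.

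In (1), a line subbundle $G$ with $\chi(G)>0$ has degree at least $g$. Each $\varphi_\alpha$ is then zero or an isomorphism. Hence all are isomorphisms, and $M_0\simeq M_1$.

In (2), suppose that $G$ has rank two and $\deg G\geq 2g-1$. By (1), its quotient line bundles have degree at least $\deg G-(g-1)\geq g$. So each $\varphi_\alpha$ is zero or surjective. Hence all are surjective, and $\deg G=2g-1$. Since $M_0$ is isomorphic to neither $M_1$ nor $M_2$, the kernel of $\varphi_0$ differs from those of $\varphi_1$ and $\varphi_2$. Thus $\varphi_0\wedge\varphi_1$ and $\varphi_0\wedge \varphi_2$ are non-zero. The first is a section of the line bundle $M_0\otimes M_1\otimes (\det G)^{-1}$ of degree one, and it vanishes at $p_1$. Therefore $\det G\simeq M_0\otimes M_1(-p_1)$. The second is then a non-zero section of $M_2\otimes M_1^{-1}(p_1)$, which is a contradiction.
\end{proof}

Subbundles of larger rank are handled by duality.

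\begin{lemma}\label{dual}
If $E$ is a cycle on $(M_\alpha,p_\alpha)$, then $E'$ is a cycle on $(M^\dagger_\alpha,p_\alpha)$, where
$$M^\dagger_\alpha=K\otimes M_\alpha^{-1}(p_\alpha+p_{\alpha+1}).$$
If $E$ has a subbundle of rank $k$ with $\chi>0$, then $E'$ has one of rank $r-k$ with $\chi>0$.
\end{lemma}
\begin{proof}
Let $t$ be a local coordinate at $p_\alpha$. Near $p_\alpha$ only the summands $M_{\alpha-1}$ and $M_\alpha$ are modified. They are replaced by the lattice spanned by $(1,\lambda_\alpha)$ and $(0,t)$. The dual lattice consists of the pairs $(a,b)$ with at most simple poles such that $a+\lambda_\alpha b$ is regular. This is a gluing of the fibers of $M_{\alpha-1}^{-1}(p_\alpha)$ and $M_\alpha^{-1}(p_\alpha)$ at $p_\alpha$, which proves the first statement. For the second, if $G\subset E$ is a subbundle, then $(E/G)'$ is a subbundle of $E'$ with $\chi((E/G)')=-\chi(E/G)=\chi(G)$.
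\end{proof}

\subsection{Examples of base bundles}

\begin{example}\label{five}
Let $C$ be any curve of genus $g\geq 2$, and let $r=5$. Choose distinct points $p_\alpha$ with $h^0(\cO_C(p_\alpha+p_\beta))=1$ for $\alpha\neq\beta$. Choose $N\in J^{g-3}$ and put
$$M_\alpha=N(p_\alpha+p_{\alpha+1}+p_{\alpha+3}).$$
Both sides of \eqref{star} equal $N(p_\alpha+p_{\alpha+3})$. Let $E$ be the cycle given by Proposition \ref{vanish}. We have
$$M_0\otimes M_1^{-1}=\cO_C(p_0+p_3-p_2-p_4),\qquad M_0\otimes M_2^{-1}=\cO_C(p_1-p_2),$$
$$M_2\otimes M_1^{-1}(p_1)=\cO_C(p_0+p_3-p_4).$$
By the choice of the points, the first two bundles are non-trivial and the third has no sections. So both parts of Lemma \ref{small} apply to $E$.

Next, the bundles $M^\dagger_\alpha=K\otimes N^{-1}(-p_{\alpha+3})$ are pairwise non-isomorphic, and
$$M^\dagger_2\otimes (M^\dagger_1)^{-1}(p_1)=\cO_C(p_1+p_4-p_0)$$
has no sections. So both parts of Lemma \ref{small} apply to $E'$ as well. By Lemma \ref{dual}, the bundle $E$ has no subbundle of rank $1$, $2$, $3$ or $4$ with $\chi>0$. Thus $E$ is semistable, and it is a base bundle of rank five.
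\end{example}

\begin{example}\label{four}
Let $C$ be hyperelliptic, and let $r=4$. Choose distinct points $p_\alpha$ such that $p_0+p_2$ and $p_1+p_3$ belong to the hyperelliptic pencil. Choose $M_0,M_1\in J^g$ general, and put
$$M_2=M_0(p_2-p_1),\qquad M_3=M_1(p_3-p_2).$$
Condition \eqref{star} holds for $\alpha=0,1$ by definition. It holds for $\alpha=2,3$ because $p_0+p_2$ and $p_1+p_3$ are linearly equivalent. Let $E$ be the cycle given by Proposition \ref{vanish}. The bundle $M_0$ is isomorphic to neither $M_1$ nor $M_2$. The bundle $M_2\otimes M_1^{-1}(p_1)=M_0\otimes M_1^{-1}(p_2)$ is general of degree one, so it has no sections. Finally $M_0^\dagger\not\simeq M_1^\dagger$, since $M_0$ and $M_1$ are general. By Lemmas \ref{small} and \ref{dual}, the bundle $E$ is a base bundle of rank four.
\end{example}

\section{Sections of a general twist}
We now turn to the restrictions on base bundles of small rank.

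\subsection{The number of sections}
Let $G$ be a vector bundle on $C$ and $j$ an integer. For general $L\in J^j$, put $a_j(G)=h^0(G\otimes L)$, and let $\rho_j(G)$ be the rank of the subsheaf of $G\otimes L$ generated by its global sections. Clearly $\rho_j(G)\leq \rho_{j+1}(G)$, and $\rho_j(G)=0$ if and only if $a_j(G)=0$. Evaluation at a general point and the Riemann--Roch theorem give
\begin{equation}\label{rr}
\rho_j(G)=a_j(G)-a_{j-1}(G),\qquad a_j(G)-a_{-j}(G')=\chi(G)+j\rk G .
\end{equation}
It follows that
\begin{equation}\label{ranks}
\rho_j(G)+\rho_{1-j}(G')=\rk G .
\end{equation}
The next lemma is an argument of Grauert--M\"ulich type. In rank two it gives back Raynaud's theorem \cite{R}.

\begin{lemma}\label{growth}
Let $E$ be a vector bundle all of whose subbundles, including $E$, have $\chi\leq 0$. If $j\leq 0$ and $\rho_j(E)>0$, then $\rho_j(E)<\rho_{j+1}(E)$.
\end{lemma}
\begin{proof}
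Suppose that $\rho_j(E)=\rho_{j+1}(E)$. For a line bundle $L$, let $G_L\subset E$ be the saturation of the image of $H^0(E\otimes L)\otimes L^{-1}\rightarrow E$. Then $L\mapsto G_L$ defines a rational map from $J^j$ to a Quot scheme of $E$. For general $A\in J^{j+1}$ and general $q\in C$, the subbundles $G_{A(-q)}\subset G_A$ have the same rank, so they are equal. By Lemma \ref{translates}(1), $G_L$ is a fixed subbundle $G\neq 0$ for general $L\in J^j$.

By construction $\rho_j(G)=\rk G$. Then \eqref{ranks} gives $a_{1-j}(G')=0$, and hence $a_{-j}(G')=0$. Now \eqref{rr} gives $0<a_j(G)=\chi(G)+j\rk G\leq 0$, which is absurd.
\end{proof}

\begin{corollary}\label{unique}
\begin{enumerate}
\item If $E$ is as in Lemma \ref{growth} and $a_0(E)>0$, then $\rk E\geq 3$.
\item If $E$ is a base bundle of rank $r\leq 4$, then $a_{-1}(E)=0$, $a_0(E)=1$ and $a_1(E)=r$.
\end{enumerate}
\end{corollary}
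\begin{proof}
In (1) we have $a_0(E')=a_0(E)-\chi(E)>0$. So $\rho_0(E)$ and $\rho_0(E')$ are both positive. By Lemma \ref{growth} and \eqref{ranks},
$$\rho_0(E)+\rho_0(E')<\rho_1(E)+\rho_0(E')=\rk E .$$
This proves (1). In (2) it shows that $\rho_0=1$ for one of the two base bundles $E$ and $E'$. For that bundle Lemma \ref{growth} gives $\rho_{-1}=0$, so $a_{-1}=0$ and $a_0=1$. Since $a_0(E)=a_0(E')$, both bundles have $a_0=1$. Then both have $\rho_0=1$ and $a_{-1}=0$. Finally $a_1(E)=r+a_{-1}(E')=r$.
\end{proof}

\subsection{The zeros of the general section}
From now on $E$ is a base bundle of rank $r\leq 4$. Everything we prove about $E$ also holds for $E'$. When $L\in J$ and $h^0(E\otimes L)=1$, we write $\sigma_L$ for a generator of $H^0(E\otimes L)$.

\begin{lemma}\label{zeros}
For general $L\in J$ the section $\sigma_L$ vanishes nowhere. The locus of $A\in J^1$ with $H^1(E\otimes A)\neq 0$ has codimension at least two.
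\end{lemma}
\begin{proof}
Let $Z_L$ be the divisor of zeros of $\sigma_L$, and let $m$ be its degree for general $L$. Since $L^{-1}(Z_L)$ is a subbundle of $E$, we have $m\leq g-1$. Suppose that $m\geq 1$. Let $Y\subset J^{-m}$ be the closure of the image of the rational map $L\mapsto L(-Z_L)$, and let $C_m$ be the $m$-th symmetric power of $C$. The map
$$Y\times C_m\longrightarrow J,\qquad (M,Z)\longmapsto M(Z)$$
has the rational section $L\mapsto (L(-Z_L),Z_L)$, so it is dominant. For a general pair $(M,Z)$, the bundle $E\otimes M$ has a nowhere vanishing section and $h^0(E\otimes M(Z))=1$. Hence $Z_{M(Z)}=Z$, and the map is birational.

The irregularity of a smooth projective model is a birational invariant and is additive in products. Both $J$ and $C_m$ have irregularity $g$, so $Y$ has irregularity zero. As $Y$ is a subvariety of an abelian variety, it is a point. Then $m=g$, which is a contradiction.

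The locus of $M\in J^{-1}$ with $H^0(E\otimes M)\neq 0$ therefore contains no divisor. Otherwise Lemma \ref{translates}(3) would give, for every $L\in J$, a non-zero section of $E\otimes L$ with a zero. Applying this to $E'$ and using Serre duality, we get the second statement.
\end{proof}

\section{The line bundle of sections}
We keep the base bundle $E$ of rank $r\leq 4$. The sheaf $\pi_*(E\otimes \cP)$ is the kernel of \eqref{complex}, so it is reflexive. It has rank one by Corollary \ref{unique}, and so it is a line bundle. We denote its inverse by $\cB_E$. In this section we compute the class of $\cB_E$.

\subsection{An upper bound}

\begin{lemma}\label{upper}
There is a divisor $D\geq 0$ on $J$ such that $\cB_E+\cB_{E'}+D\equiv r\theta$.
\end{lemma}
\begin{proof}
In \eqref{complex}, the bundles $F_0$ and $F_1$ have the same rank $n$, and $d$ has generic rank $n-1$. By relative duality the transpose $d^*:F_1^*\rightarrow F_0^*$ represents $R\pi_*(E'\otimes \cP^{-1})$. Its kernel is therefore $(-1)^*\cB_{E'}^{-1}$. The adjugate of $d$ is a non-zero section of $F_0\otimes F_1^*\otimes \Delta(E)$. At the generic point it lies in
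$$\ker d\otimes \ker d^*\otimes \Delta(E).$$
The quotients $F_0/\ker d$ and $F_1^*/\ker d^*$ are torsion free. So the displayed line bundle is a subbundle of $F_0\otimes F_1^*\otimes \Delta(E)$ outside a set of codimension at least two. The adjugate is thus a regular section of this line bundle, and we take $D$ to be its divisor. The lemma follows because $(-1)^*$ preserves numerical classes.
\end{proof}

\subsection{Values at a point}
For $z\in C$, let $\mathbb{P}(E_z)$ be the space of lines in the fiber $E_z$. By Lemma \ref{zeros} we have a rational map
$$f_z:J\dashrightarrow \mathbb{P}(E_z),\qquad L\longmapsto [\sigma_L(z)].$$

\begin{lemma}\label{values}
The line bundle $\cB_E$ is ample. For general $z$, the map $f_z$ is defined by a linear subsystem of $|\cB_E\otimes \cP_z|$ without fixed components, and its image is not contained in a line.
\end{lemma}
\begin{proof}
Let $\Sigma$ be the tautological section of $E\otimes \cP\otimes \pi^*\cB_E$ on $C\times J$. It restricts to $\sigma_L$ on a general fiber of $\pi$. By Lemma \ref{zeros}, it vanishes on no divisor that dominates $J$. If it vanished on $C\times Y$ for a divisor $Y>0$, we would get a non-zero map $\cB_E^{-1}(Y)\rightarrow \pi_*(E\otimes\cP)=\cB_E^{-1}$, which is impossible. So the zero locus of $\Sigma$ has codimension at least two, and the same is true on $\{z\}\times J$ for general $z$. The components of $\Sigma$ on $\{z\}\times J$ are sections of $\cB_E\otimes \cP_z$, and they define $f_z$. Lemma \ref{ample}, applied to the bundles $\cP_z$ with $z$ general, shows that $\cB_E$ is ample.

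Let $G$ be the smallest subbundle of $E$ that contains the images of all the maps $\sigma_L:L^{-1}\rightarrow E$. Then $a_0(G)>0$, so $\rk G\geq 3$ by Corollary \ref{unique}(1). Hence three general sections $\sigma_L$ have independent values at a general point $z$.
\end{proof}

\subsection{A lower bound}

\begin{proposition}\label{twotheta}
We have $r=4$ and $\cB_E\equiv 2\theta$.
\end{proposition}
\begin{proof}
For $A\in J^1$ and $q\in C$, we regard $\sigma_{A(-q)}$ as a section of $E\otimes A$ that vanishes at $q$. Take $z$, $A$ and $q_1,q_2,q_3$ general. By Lemmas \ref{values} and \ref{lines}, the three sections $\sigma_{A(-q_k)}$ have independent values at $z$. The non-zero section $\sigma_{A(-z)}$ vanishes at $z$. So $E\otimes A$ has four independent sections. As $a_1(E)=r\leq 4$, we conclude that $r=4$. We also see that for general $A$ and general $q_1,\dots,q_4$, the sections $\sigma_{A(-q_k)}$ form a basis of $H^0(E\otimes A)$.

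Put $\cW=\pi_*(E(o)\otimes \cP)$. By Lemma \ref{zeros}, outside a set of codimension at least two it is a vector bundle of rank four with determinant $\Delta(E(o))^{-1}$. For $q\in C$, let $\tau_q$ be the translation of $J$ by $\cO_C(o-q)$. We have $(1\times \tau_q)^*\cP\simeq \cO_C(o-q)\otimes \cP$, and hence
$$\tau_q^*\cB_E^{-1}\simeq \pi_*(E(o-q)\otimes \cP)\subset \cW .$$
For general $q_1,\dots,q_4$, the map $\bigoplus_k \tau_{q_k}^*\cB_E^{-1}\rightarrow \cW$ is generically an isomorphism, by the first paragraph. Its determinant extends to a non-zero section of
$$\Delta(E(o))^{-1}\otimes \bigotimes_{k=1}^4\tau_{q_k}^*\cB_E\ \simeq\ \Delta(E(o))^{-1}\otimes \cB_E^{4}\otimes \phi_{\cB_E}\Big(\cO_C\Big(4o-\sum_k q_k\Big)\Big).$$
Since $\cB_E$ is ample, $\phi_{\cB_E}$ is surjective. So as the $q_k$ vary, the last factor runs through a set $T$ as in Lemma \ref{ample}. That lemma shows that the class $4(\cB_E-\theta)$ is ample.

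Thus $\cB_E-\theta$ is ample, and so is $\cB_{E'}-\theta$. By Lemma \ref{upper},
$$(\cB_E-\theta)\cdot\theta^{g-1}+(\cB_{E'}-\theta)\cdot \theta^{g-1}\leq 2\theta^g=2\cdot g! .$$
By Lemma \ref{degree}, each term on the left is at least $g!$. Hence both equal $g!$, and the same lemma gives $\cB_E-\theta\equiv \theta$.
\end{proof}

\begin{corollary}\label{symmetry}
There is a line bundle $c\in J^{-1}$ such that
$$f_z(M(z))=f_z(c\otimes M^{-1})$$
for general $z\in C$ and $M\in J^{-1}$.
\end{corollary}
\begin{proof}
By Proposition \ref{twotheta}, we can write $\cB_E=\cO(\Theta_{N_1}+\Theta_{N_2})$ with $N_1,N_2\in J^{g-1}$. Put $c=K\otimes N_1^{-1}\otimes N_2^{-1}(-o)$. Given $z$, choose $N\in J^{g-1}$ with $N^2\simeq N_1\otimes N_2(o-z)$. By \eqref{poincare} and the theorem of the square,
$$\cB_E\otimes \cP_z\simeq \cO(2\Theta_N).$$
The divisor $\Theta_N$ is symmetric under the involution
$$L\longmapsto K\otimes N^{-2}\otimes L^{-1}=c(z)\otimes L^{-1}.$$
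Since all theta functions of order two are even, the map given by $|2\Theta_N|$ is invariant under this involution (see \cite[\S 4.8]{BL}). By Lemma \ref{values}, so is $f_z$. It remains to take $L=M(z)$.
\end{proof}

\section{Proof of Theorem \ref{main}}
We will use the following consequence of the residue theorem twice. Let $G$ be a vector bundle, and let $s$ be a meromorphic section of $G$ whose only pole is a simple pole at $z$. For $\beta\in H^0(G')$, the form $\langle \beta,s\rangle$ has at most one simple pole, so it is holomorphic. Hence $\beta(z)$ annihilates the polar part of $s$ at $z$.

\begin{proposition}\label{hyperelliptic}
If $C$ carries a base bundle of rank at most four, then the rank is four and $C$ is hyperelliptic.
\end{proposition}
\begin{proof}
Let $E$ be such a bundle. It has rank four by Proposition \ref{twotheta}. Let $c$ be as in Corollary \ref{symmetry}. Fix a general $M\in J^{-1}$ and put $L=c\otimes M^{-1}$, a general point of $J$. For general $z$, we regard $\sigma_{M(z)}$ as a meromorphic section of $E\otimes M$ with a simple pole at $z$. Corollary \ref{symmetry} says that
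\begin{equation}\label{polar}
\text{the polar part of $\sigma_{M(z)}$ at $z$ spans the same line in $E_z$ as $\sigma_L(z)$.}
\end{equation}
By the residue theorem, every section of $E'\otimes M^{-1}$ annihilates $\sigma_L$ at a general point, and hence identically. Since $M^{-1}=L\otimes c^{-1}$, we have proved that
\begin{equation}\label{orthogonal}
\langle H^0(E'\otimes L_0\otimes c^{-1}),\ \sigma_{L_0}\rangle=0\quad\text{for general }L_0\in J .
\end{equation}

Let $\beta$ be a generator of $H^0(E'\otimes L^{-1})$. By Lemma \ref{zeros} applied to $E'$, it defines a surjection $E\rightarrow K\otimes L^{-1}$. Its kernel $Q$ has rank three and degree $2g-2$. For general $z$, we apply \eqref{orthogonal} with $L_0=M(z)$. Here $L_0\otimes c^{-1}=L^{-1}(z)$, so $\beta$ is a section of $E'\otimes L_0\otimes c^{-1}$. Hence $\sigma_{M(z)}$ is a meromorphic section of $Q\otimes M$.

It now follows from \eqref{polar} that $\sigma_L:L^{-1}\rightarrow E$ takes its values in $Q$. By Lemma \ref{zeros} it identifies $L^{-1}$ with a subbundle of $Q$. The quotient $R=Q/L^{-1}$ has rank two and degree $2g-2$.

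We use the residue theorem a second time, now for the bundle $Q\otimes M$. By \eqref{polar}, every section of $(Q\otimes M)'$ annihilates $\sigma_L$. In other words, all sections of $(Q\otimes M)'$ lie in the rank two subbundle $F=(R\otimes M)'$. Therefore
$$h^0(F)\geq -\chi(Q\otimes M)=3(g-1)-(2g-5)=g+2,\qquad \deg F=2g .$$

Since $R$ has rank two, $F$ is the tensor product of $R$ with a line bundle of degree one. So a line subbundle of $F$ of degree $e$ gives a line subbundle of $R$ of degree $e-1$. Its preimage in $Q$ is a rank two subbundle of $E$ of degree $e-1$. By semistability, $e\leq 2g-1$. On the other hand $h^0(F)\geq 3$, so $F$ has a non-zero section with a zero. We get an exact sequence
$$0\longrightarrow A_1\longrightarrow F\longrightarrow A_2\longrightarrow 0,$$
where $A_1$ and $A_2$ are line bundles whose degrees lie between $1$ and $2g-1$.

Suppose that $C$ is not hyperelliptic. By Clifford's theorem and Riemann--Roch, a line bundle $A\not\simeq K$ with $1\leq \deg A\leq 2g-1$ satisfies $h^0(A)\leq (\deg A+1)/2$. If neither $A_1$ nor $A_2$ is isomorphic to $K$, this gives $h^0(F)\leq g+1$. If one of them is $K$, then the other has degree two and $h^0\leq 1$, and again $h^0(F)\leq g+1$. Both cases contradict $h^0(F)\geq g+2$.
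\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In cases (1) and (2), Proposition \ref{hyperelliptic} shows that there is no base bundle of rank $r$. Hence $|\cL|$ is base point free. In all other cases either $r\geq 5$, or $r=4$ and $C$ is hyperelliptic. If $r\geq 5$, the direct sum of the bundle of Example \ref{five} and $r-5$ line bundles of degree $g-1$ is a base bundle of rank $r$. If $r=4$ and $C$ is hyperelliptic, Example \ref{four} gives a base bundle.
\end{proof}

\section{The theta map in low rank}
We end with two consequences. The first is a characterization of hyperelliptic curves.

\begin{corollary}
The theta map $\SU_C(4)\dashrightarrow |4\Theta|$ is a morphism if and only if $C$ is not hyperelliptic, and it is then finite. For $r\geq 5$ the theta map on $\SU_C(r)$ is never a morphism.
\end{corollary}
\begin{proof}
The variety $\SU_C(r)$ is locally factorial with Picard group $\mathbb{Z}\cL$ by \cite{DN}, and $h^0(\cL)=r^g>1$. So $|\cL|$ has no fixed components, and its base locus is the indeterminacy locus of the theta map. The statements now follow from Theorem \ref{main} and the ampleness of $\cL$.
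\end{proof}

\begin{corollary}
The least rank of a base bundle is four if $C$ is hyperelliptic and five otherwise. Every base bundle of that rank is stable. In particular, on a non-hyperelliptic curve the bundles of Example \ref{five} are stable.
\end{corollary}
\begin{proof}
The first statement is Theorem \ref{main}. If no Jordan--H\"older factor of a semistable bundle $E$ with $\chi(E)=0$ is a base bundle, then a general twist of $E$ has no sections. So every base bundle has a Jordan--H\"older factor that is a base bundle, and one of least rank is stable.
\end{proof}

\end{document}
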